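\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\e}{\epsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[Lower bounds for Dirichlet data]{Lower bounds for Dirichlet data on long curves in a negatively curved surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a compact negatively curved surface, we show that the Dirichlet data alone, or the Neumann data alone, of all high energy eigenfunctions are bounded below on every sufficiently long non-geodesic curve of bounded geometry. This establishes Zelditch's conjectured restriction bound for such curves, including long horocycle arcs and large circles. The main step is a theorem excluding common quasimodes for an open set of tuples of area preserving maps.
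\end{abstract}

\maketitle

\section{Introduction}

This article concerns lower bounds for the restriction of Laplace eigenfunctions to a curve when no normal derivative is available. Throughout, $(M,g)$ is a compact, connected, negatively curved surface without boundary, and
$$
-\Delta_g\varphi_j=\lambda_j^2\varphi_j,\qquad \|\varphi_j\|_{L^2(M)}=1,\qquad h_j=\lambda_j^{-1}.
$$
Galkowski and Zelditch \cite{GZ} proved that on every smooth curve $H$, with unit normal $\nu$,
\begin{equation}\label{CD}
\|\varphi_j\|_{L^2(H)}+\|h_j\partial_\nu\varphi_j\|_{L^2(H)}\geq c_H>0.
\end{equation}
On the fixed curve of an isometric reflection, neither term can be dropped. Zelditch \cite[Conjecture 4.12]{Ze} conjectured that on a hyperbolic surface the first term alone is bounded below when $H$ is asymmetric. We prove such a bound for long curves, in constant and in variable curvature.

A \emph{curve} is a smooth unit speed immersion of a compact interval, and $\kappa$ is its geodesic curvature. We write $|H|$ for the one dimensional Hausdorff measure of its image $H$, so that retraced pieces are counted once. Given positive numbers $\bA=(A_j)_{j\geq0}$, a curve is \emph{$\bA$-bounded} if $|\kappa^{(j)}|\leq A_j$ for all $j$. Let $P=-h^2\Delta_g-1$.

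\begin{theorem}\label{thm1}
For every $\bA$ and $\kappa_0>0$ there is $L_0$ with the following property. If $H$ is an $\bA$-bounded curve with $\max|\kappa|\geq\kappa_0$ and $|H|\geq L_0$, then there are $C_H,h_0>0$ such that for $0<h<h_0$ and $u\in H^2(M)$,
\begin{equation}\label{MAIN}
\|u\|_{L^2(M)}\leq C_H\min\big(\|u\|_{L^2(H)},\|h\partial_\nu u\|_{L^2(H)}\big)+\frac{C_H\log(1/h)}{h}\|Pu\|_{L^2(M)}.
\end{equation}
In particular, for all sufficiently large $j$,
\begin{equation}\label{LB}
\|\varphi_j\|_{L^2(H)}\geq C_H^{-1}\qquad\text{and}\qquad\|h_j\partial_\nu\varphi_j\|_{L^2(H)}\geq C_H^{-1}.
\end{equation}
\end{theorem}

No subsequence is discarded, and nothing generic or arithmetic is assumed about $M$ or $H$.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] If $M$ is hyperbolic, there is $L_0(M)$ such that \eqref{LB} holds on every horocycle arc and every (immersed) circle of length at least $L_0(M)$.
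\item[(ii)] Let $c:[0,\infty)\to M$ be $\bA$-bounded, with image of infinite length. If $c$ is not a geodesic, then \eqref{LB} holds on $c([0,T])$ for all large $T$.
\end{itemize}
\end{corollary}

Part (ii) is immediate. For (i), a horocycle or circle in $\mathbb H^2$ meets each of its nontrivial deck translates in at most two points, so $|H|$ is the length.

Length is used only to find two strands of $H$ which run close together. Theorem \ref{thm1} follows from the next result, in which one may take $c_0=c_1$. In that case it says that the normal derivative in \eqref{CD} can be traded for the restriction to a second curve, at a distance independent of the wavelength.

\begin{theorem}\label{thm2}
For every $\bA$ and $\kappa_0,\ell>0$ there is $\eta_0>0$ with the following property. Let $c_0,c_1:[-2\ell,2\ell]\to M$ be $\bA$-bounded, with $\max|\kappa|\geq\kappa_0$ on $c_0$. Let
$$
c_2(s)=\exp_{c_1(s)}\big(d(s)\nu(s)\big),\qquad |d^{(j)}|\leq A_j,\quad |d|\leq\eta_0,\quad d\not\equiv0\text{ on }[-\ell,\ell].
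$$
Then \eqref{MAIN} holds for the union $H$ of the three arcs.
\end{theorem}

\begin{rem}
We do not prove Zelditch's conjecture in full. A single short arc is not covered, and neither are geodesics. The constants $L_0$ and $\eta_0$ come from a compactness argument and are not explicit.
\end{rem}

\subsection{Background}

For asymmetric curves, the quantum ergodic restriction theorems of Toth--Zelditch \cite{TZ} and Dyatlov--Zworski \cite{DZ} give a lower bound on Dirichlet data along a subsequence of density one. For the whole sequence, Jung \cite{Ju} obtained exponentially small lower bounds on circles and closed horocycles in hyperbolic surfaces. Ghosh--Reznikov--Sarnak \cite{GRS} obtained the lower bound $c_\e\lambda^{-\e}$ on closed horocycles for Hecke--Maass forms on the modular surface. On the standard flat torus, Bourgain--Rudnick \cite{BR} proved a uniform bound on curved arcs by arithmetic methods. On general surfaces curvature of $H$ is not enough: Wu--Xiao \cite{WX} construct non-geodesic curves in Liouville tori on which infinitely many eigenfunctions vanish.

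As in \cite{GZ}, our global input is the estimate of Dyatlov--Jin \cite{DJ} and Dyatlov--Jin--Nonnenmacher \cite[Theorem 2]{DJN}. If $a\in C_c^\infty(T^*M)$ and $a|_{S^*M}\not\equiv0$, then for small $h$ and $u\in H^2(M)$,
\begin{equation}\label{DJN}
\|u\|_{L^2}\leq C_a\|Op_h(a)u\|_{L^2}+\frac{C_a\log(1/h)}{h}\|Pu\|_{L^2}.
\end{equation}

The new difficulty is cancellation. If $u|_H$ is small, then the waves crossing $H$ in mirror image directions cancel. Hence $u$ is almost invariant under a Fourier integral operator quantizing reflection in $H$. Defect measures cannot exclude this, because Liouville measure is itself invariant under reflection. One has to work below the scale of a wave packet.

\subsection{\label{QUASI} A result on common quasimodes}

Let $h$ run through a sequence tending to $0$, and let $v,v'$ be bounded families in $L^2(\R)$. We write $v\equiv v'$ on an open set $\Omega\subset T^*\R=\R^2$ if $\|Op_h(\chi)(v-v')\|\to0$ for all $\chi\in C_c^\infty(\Omega)$. Here $Op_h$ is the Weyl quantization. Fourier integral operators are semiclassical, compactly microlocalized and of order zero \cite{Zw}. Their amplitudes are bounded in $C_c^\infty$ but may otherwise depend on $h$.

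A symplectic germ $\Phi$ at $\rho$ \emph{takes $v$ to $v'$} if there is a Fourier integral operator $U$ associated with $\Phi$ such that
$$
U^*U=1+O(h)\ \text{ microlocally near }\rho,\qquad Uv\equiv v'\ \text{ near }\Phi(\rho).
$$
A \emph{symmetry} of $v$ is a smooth symplectomorphism between open subsets of $\R^2$, all of whose germs take $v$ to $v$. Compositions and inverses of symmetries are symmetries. Let $B_R$ be the open disc of radius $R$ about $0$.

\begin{theorem}\label{thm3}
There are a finite set $\mathcal F$ of compositions of polynomial shears of $\R^2$, an integer $k$, and $\e>0$ with the following property. If each element of $\mathcal F$ lies within $\e$ in $C^k(B_{20})$ of a symmetry of $v$, then $v\equiv0$ on $B_1$.
\end{theorem}

The proof follows the pattern of the spectral gap theorem of Bourgain--Gamburd \cite{BG}: a random product of length $O(\log(1/h))$ is shown to be almost uniformly spread, and an orthogonality relation then gives decay. That theorem needs a Diophantine condition, whereas the hypothesis here is open. The reason is that a hyperbolic map contracts the $j$-th derivative of an unstable curve at a rate proportional to $j$. By randomizing many derivatives, we produce entropy much faster than distortion, in a way that survives perturbation.

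To apply Theorem \ref{thm3}, we show that reflections in two close curves approximately generate all area preserving maps on a small disc. Ratios of nearby reflections were studied by Perline and by Glutsyuk; see \cite{Gl}, where density is proved when \emph{all} small deformations of a curve are allowed. We have only one deformation. We compensate with the singularity of reflection at glancing and with the hyperbolicity of the geodesic flow.

\subsection{Outline of the article}
Section \ref{TRACE} turns small Dirichlet or Neumann data into symmetries. Section \ref{RANDOM} constructs $\mathcal F$ and proves a non-concentration estimate for random products. Section \ref{AVERAGE} studies the corresponding averages of Fourier integral operators, and Section \ref{PACKET} proves Theorem \ref{thm3}. Theorems \ref{thm2} and \ref{thm1} are deduced in Section \ref{GLANCE}.

\section{\label{TRACE} One-sided traces and reflection}

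Suppose that $\|u\|_{L^2(M)}=1$ and $\|Pu\|_{L^2(M)}=o(h)$. Let $\Sigma$ be an embedded open arc with Fermi coordinates $(s,y)$, and let $B^*\Sigma=\{(s,\xi'):|\xi'|<1\}$. Each $\rho\in B^*\Sigma$ is the projection of two covectors $\rho^\pm\in S^*M$, which are mirror images in $\Sigma$. The next lemma collects standard facts about the hyperbolic region.

\begin{lemma}\label{l:trace}
There are bounded families $v_\Sigma^\pm$ in $L^2(\Sigma)$, defined microlocally on any compact subset of $B^*\Sigma$, with the following properties.
\begin{itemize}
\item[(i)] If $v_\Sigma^\pm\equiv0$ near $\rho$, then $\|Op_h(a)u\|\to0$ for some $a\in C_c^\infty(T^*M)$ with $a(\rho^\pm)\neq0$.
\item[(ii)] If a geodesic crosses $\Sigma$ and $\Sigma'$ transversally, then the germ of the Poincar\'e map $B^*\Sigma\to B^*\Sigma'$ takes $v_\Sigma^\pm$ to $v_{\Sigma'}^{\pm'}$, where the signs are those of the two crossings.
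\item[(iii)] If $\|u\|_{L^2(\Sigma)}\to0$, then $v_\Sigma^+\equiv-v_\Sigma^-$. If $\|h\partial_\nu u\|_{L^2(\Sigma)}\to0$, then $v_\Sigma^+\equiv v_\Sigma^-$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X_\pm$ be a microlocal cutoff to a small neighborhood of the points $\rho^\pm$ over the given compact set, equal to $1$ near these points. There $P$ is an elliptic multiple of $hD_y\mp\Lambda_\pm(y)$, where $\Lambda_\pm$ is tangential with real principal symbol, equal to $\lambda=\sqrt{1-\xi'^2}$ at $y=0$; see \cite[Section 6]{GZ}. Thus $(hD_y\mp\Lambda_\pm)X_\pm u=O(h)$ in $L^2$. For small $y$ it is $o(h)$ after tangential microlocalization near $\rho$, because the commutator with $X_\pm$ is then microlocalized off $S^*M$. By the energy estimate,
$$
v_\Sigma^\pm:=Op_h(\lambda^{1/2})\big((X_\pm u)|_{y=0}\big)
$$
is bounded. By Duhamel's formula, $u=\tilde u+o(1)$ microlocally near $\rho^\pm$, where $\tilde u$ solves $(hD_y\mp\Lambda_\pm)\tilde u=0$ with data $(X_\pm u)|_{y=0}$. This gives (i).

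The microlocal solution $\tilde u$ is a Fourier integral operator applied to $v_\Sigma^\pm$. Continue it along the geodesic using $e^{-itP/h}$. Since $e^{-itP/h}u=u+o(1)$, we still have $u=\tilde u+o(1)$ near the crossing with $\Sigma'$, and the energy estimate gives the same relation between the one-sided traces there. Restriction to $\Sigma'$ produces a Fourier integral operator associated with the Poincar\'e map. The transport equation conserves flux, so with the weights $\lambda^{1/2}$ this operator is unitary up to $O(h)$. This proves (ii).

The part of $u$ microlocalized off $S^*M$ has Dirichlet and Neumann traces of size $O(h^{-1/2}\|Pu\|)+O(h^\infty)$, by ellipticity. Hence
$$
u|_\Sigma\equiv Op_h(\lambda^{-1/2})(v_\Sigma^++v_\Sigma^-),\qquad hD_yu|_\Sigma\equiv Op_h(\lambda^{1/2})(v_\Sigma^+-v_\Sigma^-),
$$
and (iii) follows.
\end{proof}

\begin{corollary}\label{c:broken}
Suppose that the Dirichlet or the Neumann data of $u$ tend to $0$ in $L^2(H)$. Consider a local symplectomorphism of $B^*\Sigma$ obtained by following geodesics forwards or backwards, with finitely many transversal reflections in $H$, from one positive crossing of $\Sigma$ to another. Then it is a symmetry of $v_\Sigma^+$.
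\end{corollary}

The local quantizations of a symmetry can be patched together.

\begin{lemma}\label{l:patch}
Let $\Phi$ be a symmetry of $v$, and let $0\leq\chi\leq1$ be smooth and compactly supported in its domain. There is a Fourier integral operator $U$ associated with $\Phi$, microlocalized over $\supp\chi$ and with principal symbol of modulus at most $\chi$, such that
$$
Uv=Op_h(\chi\circ\Phi^{-1})v+o(1).
$$
Moreover, $\Phi$ preserves every defect measure of $v$.
\end{lemma}

\begin{proof}
Write $\chi=\sum\chi_j$ with $\chi_j\geq0$ supported where a local quantization $U_j$ is available, and put $U=\sum U_jOp_h(\chi_j)$. Both statements follow from Egorov's theorem.
\end{proof}

\section{\label{RANDOM} A random hyperbolic map}

Sections \ref{RANDOM}--\ref{PACKET} use four parameters, fixed in this order: a large integer $q$, a small $\e_0>0$, a large integer $m$, and a small $\theta>0$. We put $k=2m$. The letter $C$ denotes constants independent of all four, and $K$ denotes constants which may depend on $q,\e_0,m$ but not on $\theta$. The number $\e$ is chosen after $\theta$, and the limit $h\to0$ is taken last.

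\subsection{Random charts}

On $\R^2_{x,\xi}$ let
$$
\sD(x,\xi)=(\xi/\theta,-\theta x),\qquad \Pi=[-1,1]\times[-\theta,\theta].
$$
Then $\sD\Pi=\Pi$ and $\sD^{-1}=-\sD$. For $0\leq i\leq q$ let $\vartheta_i=i\pi/(4q)$. A vector has \emph{direction $i$} if the line it spans is within angle $1/(10q)$ of the line at angle $\vartheta_i$.

In the diagonal coordinates $(y_1,y_2)=2^{-1/2}(x+\xi,x-\xi)$, consider the shears
$$
G_1(y_1,y_2)=(y_1,y_2+p_1(y_1)),\qquad G_2(y_1,y_2)=(y_1+p_2(y_2),y_2).
$$
Here $p_1,p_2$ are polynomials of degree at most $k$ with coefficients in $[-\tau,\tau]$. We take $\tau=\tau(q,k)$ so small that $G_1$, $G_2$ and $(G_2G_1)^{\pm1}$ are within $1/(100q)$ of the identity in $C^1(B_{20})$. A \emph{chart of type $i$} is a map
$$
S(\rho)=G_2G_1(R_{-\vartheta}\rho-b),\qquad |\vartheta-\vartheta_i|\leq\tfrac1{100q},\quad |b|\leq3,
$$
where $R_\vartheta$ is a rotation. Note that $S^{-1}(3\Pi)\subset B_7$.

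\begin{lemma}\label{l:charts}
For $1\leq i\leq q$ there is a finitely supported probability law on charts of type $i$ with the following properties.
\begin{itemize}
\item[(a)] $\PP(S\rho\in\Pi)\leq C\theta$ for all $\rho$, and $\PP(S\rho\in\frac14\Pi)\geq\theta/C$ for $\rho\in B_1$.
\item[(b)] $\E\big[1_{\Pi}(S\rho)\,|\sD\,dS(\rho)e|^{-1}\big]\leq K\theta^2\log(1/\theta)$ for all $\rho$ and unit vectors $e$.
\item[(c)] Let $\gamma$ be a germ of a parametrized curve with $\gamma(0)\in B_7$, $\gamma'(0)$ a unit vector of direction $i$, and $|\gamma^{(j)}(0)|\leq1/\theta$ for $j\leq k$. Then for $2\leq J\leq k$,
$$
\PP\big(|(S\circ\gamma)^{(j)}(0)|\leq\theta^{j-2}\text{ for }2\leq j\leq J\big)\leq K\theta^{(J-1)(J-2)}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
First take $b$, $\vartheta$ and the coefficients independent and uniformly distributed. Then (a) holds because $G_2G_1$ preserves area and $R_{-\vartheta}\rho-b$ is uniform on a disc of radius $3$, which contains $B_2$ if $\rho\in B_1$.

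For $\rho\in B_7$, the point $S\rho$ and the angle $\omega$ of $dS(\rho)e$ have joint density at most $K$. So (b) follows from
$$
\int_0^{2\pi}\frac{d\omega}{\theta+|\sin\omega|/\theta}\leq C\theta\log(1/\theta).
$$

For (c), fix $b,\vartheta$ and write $R_{-\vartheta}\gamma-b=(y_1(t),y_2(t))$, so that $|y_1'(0)|,|y_2'(0)|\geq0.6$. The Taylor coefficients of $p_1$ at $y_1(0)$ are bounded by $K$ and have joint density at most $K$. The second diagonal coordinate of $S\circ\gamma$ is $\tilde y_2=y_2+p_1(y_1)$. Its $j$-th derivative is $p_1^{(j)}(y_1)(y_1')^j$ plus terms involving only lower derivatives of $p_1$. Given the lower Taylor coefficients, the $j$-th one is therefore confined to an interval of length $K\theta^{j-2}$. This has probability at most $K\prod_{j=2}^J\theta^{j-2}$. Given $p_1$, the same argument applies to $p_2$ and the first coordinate $y_1+p_2(\tilde y_2)$, since $|\tilde y_2'(0)|\geq1/2$. The product of the two bounds is (c).

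These arguments are unaffected if the rectangles and thresholds are changed by a factor $2$, and the relevant points, vectors and jets range over compact sets. Hence (a)--(c) survive rounding the parameters to a sufficiently fine finite grid.
\end{proof}

\subsection{The set $\mathcal F$ and its perturbations}

Cover $B_{10}$ by finitely many discs of radius $1/2$ centered in $B_{10}$. Let $\mathcal F$ consist of the translations moving their centers to $0$, and of the maps $(S')^{-1}\sD S$, where $S,S'$ lie in the support of the same law from Lemma \ref{l:charts}. Affine symplectic maps are compositions of shears, so $\mathcal F$ has the form required in Theorem \ref{thm3}.

Suppose from now until the end of Section \ref{PACKET} that $v$ satisfies the hypothesis of that theorem. For each pair $(S,S')$ choose a symmetry $\Phi$ approximating $(S')^{-1}\sD S$. The pair gives a \emph{direct letter} $a$ and a \emph{reversed letter} $\bar a$, with data
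$$
(\Phi_a,S_a^-,S_a^+)=(\Phi,S,S'),\qquad(\Phi_{\bar a},S_{\bar a}^-,S_{\bar a}^+)=(\Phi^{-1},S',S),
$$
and we set $\bar{\bar a}=a$. A \emph{random letter of type $i$} is obtained by drawing $S,S'$ independently from the $i$-th law and then choosing one of the two letters with probability $1/2$. Both $S_a^-$ and $S_a^+$ then have the $i$-th law.

We take $\e$ so small that $\sD_a:=S_a^+\Phi_a(S_a^-)^{-1}$ is defined on $2\Pi$ and lies within $\theta^2$ of $\pm\sD$ in $C^k(2\Pi)$, for every letter. Then the first two derivatives of $\Phi_a$ on $(S_a^-)^{-1}(2\Pi)$ are bounded by $K/\theta\leq\theta^{-2}$. Put $\Omega_a=(S_a^-)^{-1}\Pi$. Since $|\sD e|\geq\theta|e|$, Lemma \ref{l:charts} gives, for all $\rho$ and unit vectors $e$,
\begin{equation}\label{ONESTEP}
\PP(\rho\in\Omega_a)\leq C\theta,\qquad \E\big[1_{\Omega_a}(\rho)\,|d\Phi_a(\rho)e|^{-1}\big]\leq K\theta^2\log(1/\theta).
\end{equation}

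A sequence $i_1,\dots,i_n\in\{1,\dots,q\}$ is \emph{reduced} if $i_s\neq i_{s+1}$ for all $s$. Fix such a sequence and put $i_0=0$. Let $w=(a_1,\dots,a_n)$ be a word of independent random letters of these types, and let $\Phi_w=\Phi_{a_n}\circ\dots\circ\Phi_{a_1}$. Let $\Omega_w$ be the set of points whose successive images lie in $\Omega_{a_1},\dots,\Omega_{a_n}$. By \eqref{ONESTEP},
\begin{equation}\label{SURVIVE}
\PP(\rho\in\Omega_w)\leq(C\theta)^n.
\end{equation}

\begin{lemma}\label{l:incl}
Let $\gamma_0(t)=(t,\xi_0)$ and $\gamma_s=\Phi_{a_s}\circ\gamma_{s-1}$. Then
$$
I_s=\{t:\gamma_0(t)\in\Omega_{(a_1,\dots,a_s)}\}
$$
is an interval. On it, $\gamma_s'$ has direction $i_s$, and for $2\leq j\leq k$,
\begin{equation}\label{INCL}
\frac1{K\theta}\leq\frac{|\gamma_s'|}{|\gamma_{s-1}'|}\leq\frac K\theta,\qquad|\gamma_s^{(j)}|\leq K|\gamma_s'|^j,\qquad|(S_{a_s}^+\circ\gamma_s)^{(j)}|\leq K\theta^{j-1}|\gamma_s'|^j.
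\end{equation}
The curve $\gamma_s(I_s)$ has length at most $15$, and $|\gamma_s'|$ varies by at most a factor $K$ on $I_s$.
\end{lemma}

\begin{proof}
Choose $K_1$, independent of $\theta$, such that the inverse of any chart sends curves $c$ in $2\Pi$ with $|c^{(j)}|\leq|c'|^j$ to curves $\gamma$ with $|\gamma^{(j)}|\leq K_1|\gamma'|^j$. We argue by induction, with $K_1$ as the constant in the middle inequality.

Since $i_{s-1}\neq i_s$, the tangent to $S_{a_s}^-\circ\gamma_{s-1}$ makes an angle between $1/(2q)$ and $1$ with the horizontal wherever $\gamma_{s-1}\in B_7$. Both of its coordinates $x,\xi$ are thus monotone, and $I_s$ is an interval.

Fix a point of $I_s$ and rescale $t$ so that $|\gamma_{s-1}'|=1$ there. The curve
$$
c=\sD_{a_s}\circ S_{a_s}^-\circ\gamma_{s-1}=S_{a_s}^+\circ\gamma_s
$$
has $|c'|\geq(K\theta)^{-1}$, slope at most $K\theta^2$, and derivatives at most $K/\theta$. Hence $|c^{(j)}|\leq K\theta^{j-1}|c'|^j\leq|c'|^j$ for small $\theta$. Applying $(S_{a_s}^+)^{-1}$ closes the induction.

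The length bound holds because $\gamma_s$ lies in $B_7$ and has almost constant direction. The last claim follows by integrating $|(\log|\gamma_s'|)'|\leq K|\gamma_s'|$.
\end{proof}

\subsection{Non-concentration at several points}

We fix the scales
\begin{equation}\label{SCALES}
\delta=h^2=\theta^N,\qquad n=\lfloor\e_0N\rfloor,\qquad L=\theta^{-n}\leq\delta^{-\e_0},\qquad\sigma=\delta^{1/m^2},\qquad\alpha=10^{-3},
\end{equation}
where the first equation defines the real number $N$. For small $\theta$ we have $K^n\leq\min(L,\sigma^{-1})$. For $\rho\in\Omega_w$ put
$$
j_w(\rho)=\big(\Phi_w(\rho),\partial_x\Phi_w(\rho)\big)\in\R^4.
$$
The next estimate says that the values of $j_w$ at $m$ points fill out almost all of the available $4m$ dimensions, at a scale $\delta$ far below $L^{-1}$.

\begin{proposition}\label{p:multi}
Let $\rho_1,\dots,\rho_m$ lie on a horizontal line, at mutual distances at least $\sigma/L$. Let $\square_1,\dots,\square_m\subset\R^4$ be cubes of side $\delta$. Then, for small $h$,
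$$
\PP\big(\rho_l\in\Omega_w\text{ and }j_w(\rho_l)\in\square_l\text{ for all }l\big)\leq\delta^{(4-\alpha/2)m}.
$$
\end{proposition}

\begin{proof}
Write $\rho_l=\gamma_0(t_l)$ and let $\mathcal W$ be the set of words in question. For $2k\leq s<n$ put
$$
J_s=\min\big(k-1,\lfloor(1-\alpha/20)N/s\rfloor\big).
$$
We claim that, once the last $s$ letters are fixed, the letters $a_{n-s}$ which occur in words of $\mathcal W$ form a set of probability at most $K\theta^{(J_s-1)(J_s-2)}$.

Fix one word $\tilde w\in\mathcal W$ with the given last $s$ letters, and let $w$ be any other. Their curves are defined on the convex hull of the $t_l$, by Lemma \ref{l:incl}. Undoing the common letters, whose inverses have two derivatives bounded by $\theta^{-2}$, gives
$$
|\gamma_{n-s}(t_l)-\tilde\gamma_{n-s}(t_l)|+|\gamma_{n-s}'(t_l)-\tilde\gamma_{n-s}'(t_l)|\leq L^5\delta.
$$
Reparametrize both curves by $t'=|\tilde\gamma_{n-s}'(t_1)|(t-t_1)$, and call them $\gamma,\tilde\gamma$. The preceding bound persists, and Lemma \ref{l:incl} shows that:
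\begin{itemize}
\item their derivatives up to order $k$ are bounded by $K$;
\item the nodes $t_l'$ lie in an interval of length at most $K(K\theta)^s\leq\theta^k$;
\item the nodes are separated by at least $K^{-n}\sigma\theta^s\geq\sigma^2\theta^s$.
\end{itemize}
Let $j\leq J_s$. Since $j\leq2m-1$, we can form a divided difference of $\gamma-\tilde\gamma$ of order $j$, using each node at most twice. Its size is at most
$$
KL^5\delta(\sigma^2\theta^s)^{-j}\leq K\delta^{\alpha/20-5\e_0-4/m}\leq\theta^k,
$$
provided $5\e_0+4/m<\alpha/20$. By the mean value theorem it differs from $(\gamma-\tilde\gamma)^{(j)}(0)/j!$ by at most $K\theta^k$. So the $J_s$-jets of $\gamma$ and $\tilde\gamma$ at $0$ agree to within $K\theta^k$. The last inequality in \eqref{INCL}, applied to $w$, now gives
$$
|(S_{a_{n-s}}^+\circ\tilde\gamma)^{(j)}(0)|\leq K\theta^{j-1}\leq\theta^{j-2},\qquad2\leq j\leq J_s.
$$
The germ $\tilde\gamma$ does not depend on $w$, so Lemma \ref{l:charts}(c) proves the claim.

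Revealing the letters from last to first, we get $\PP(\mathcal W)\leq K^n\theta^{E}$, where
$$
E=\sum_s(J_s-1)(J_s-2)=\sum_{j=2}^{2m-1}2(j-2)\,\#\{s:J_s\geq j\}.
$$
For $1/\e_0\leq j<2m$, the last cardinality is at least $(1-\alpha/20)N/j-K$. Hence
$$
E\geq2(2m-\e_0^{-1}-1)(1-2\e_0)(1-\alpha/20)N-K\geq4m(1-\alpha/10)N
$$
for $\e_0$ small, $m$ large and $h$ small. Since $K^n\leq\delta^{-\e_0}$, the proposition follows.
\end{proof}

\section{\label{AVERAGE} Averages of Fourier integral operators}

Fix $0\leq\chi\leq1$, with $\chi^{1/2}$ smooth, equal to $1$ on $\frac14\Pi$ and supported in $\frac12\Pi$. For a direct letter let $\chi_a=\chi\circ S_a^-$, and let $U_a$ be given by Lemma \ref{l:patch}. For its reverse let $\chi_{\bar a}=\chi_a\circ\Phi_a^{-1}$ and $U_{\bar a}=U_a^*$. For every letter, $\supp\chi_a$ lies in the interior of $\Omega_a$, and $\|U_a\|\leq2$ for small $h$. Define the self-adjoint operators
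$$
W_i=\theta^{-1}\,\E\,U_a,\qquad a\text{ a random letter of type }i.
$$
We have $U_a=Op_h(\tilde\chi_{\bar a})U_aOp_h(\tilde\chi_a)+O(h^\infty)$ for cutoffs $0\leq\tilde\chi_a\leq1$ supported in $\Omega_a$. By \eqref{ONESTEP}, $\theta^{-1}\E\tilde\chi_a^2\leq C$. The calculus and the Cauchy--Schwarz inequality therefore give, for small $h$,
\begin{equation}\label{TRIV}
\|W_i\|\leq C_0,\qquad\theta^{-1}\,\E\|U_a^*f\|^2\leq C_0\|f\|^2,
\end{equation}
where $C_0\geq1$ is independent of the four parameters. A product $W_{i_p}\cdots W_{i_1}$ is \emph{reduced} if its sequence of types is.

\subsection{A lower bound for reduced products}

\begin{lemma}\label{l:lower}
Let $q$ be a sufficiently large absolute constant. Suppose that $v$ has defect measure $\mu$ with $\mu(B_1)>0$. Then for small $h$ and every $p\geq1$, some reduced product of length $p$ has norm greater than $q^{-p}$.
\end{lemma}

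\begin{proof}
The symmetries approximating the translations in $\mathcal F$ map the corresponding discs into $B_1$ and preserve $\mu$. Hence $\mu(B_{10})\leq C\mu(B_1)$. Let $v_0=Op_h(\Psi)v$, where $\Psi\in C_c^\infty(B_{10};[0,1])$ equals $1$ on $B_8$. By Lemmas \ref{l:patch} and \ref{l:charts}(a),
$$
\langle W_iv_0,v_0\rangle\longrightarrow\theta^{-1}\,\E\int\chi\circ S\,d\mu\geq\mu(B_1)/C.
$$
After increasing $C_0$, we have $v_0\neq0$ and $\langle W_iv_0,v_0\rangle\geq\|v_0\|^2/C_0$ for small $h$. Take $q\geq8C_0^4$.

We use the classical generating function for words without repeated neighbors (Smirnov words). If the conclusion fails for some $p$, then
$$
Z(z)=1+\sum_{l\geq1}z^l\sum_{\text{reduced}}W_{i_l}\cdots W_{i_1}
$$
converges in norm for $|z|<1$. Let $Z_i$ be the sum of the terms whose leftmost factor is $W_i$. Then $Z=1+\sum Z_i$ and $Z_i=zW_i(Z-Z_i)$. So for $0\leq z\leq z_0:=1/(4C_0^3)$,
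$$
Y(z)Z(z)=1,\qquad Y(z):=1-\sum_{i=1}^qzW_i(1+zW_i)^{-1}.
$$
The operator $Y(z)$ is self-adjoint and surjective, hence invertible. Since $Y(0)=1$, continuity gives $Y(z_0)>0$. But $t/(1+t)\geq t-2t^2$ for $|t|\leq1/2$, and so
$$
\langle Y(z_0)v_0,v_0\rangle\leq\Big(1-q\Big(\frac{z_0}{C_0}-2z_0^2C_0^2\Big)\Big)\|v_0\|^2=\Big(1-\frac q{8C_0^4}\Big)\|v_0\|^2\leq0.
$$
This is a contradiction.
\end{proof}

\subsection{Wave packets}

Let $\sT_\rho$ be the Weyl translation by $\rho\in\R^2$, and let $\sM(A)$ be a metaplectic operator quantizing $A\in SL_2(\R)$. Put
$$
e_0=(\pi h)^{-1/4}e^{-x^2/2h},\qquad e_\rho=\sT_\rho e_0,\qquad \T f(\rho)=(2\pi h)^{-1/2}\langle f,e_\rho\rangle.
$$
Moyal's identity states that
\begin{equation}\label{MOYAL}
\int_{\R^2}|\langle\sT_bf,f'\rangle|^2\,db=2\pi h\,\|f\|^2\|f'\|^2.
\end{equation}
In particular $\T:L^2(\R)\to L^2(\R^2)$ is an isometry. We say that $f$, with $\|f\|\leq1$, is \emph{concentrated} in a set if $\T f=O(h^\infty)$ in $L^2$ outside it. Put $r=h^{0.49}$. The following is a form of the usual propagation of coherent states \cite{CR}.

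\begin{lemma}\label{l:local}
Let $f$ be concentrated in the disc $B(\rho,\varrho)$, where $r\leq\varrho\leq h^{0.48}$. If $\rho\notin\Omega_a$, then $U_af=O(h^\infty)$. If $\rho\in\Omega_a$, there is a number $c_a(\rho)$ with $|c_a(\rho)|\leq\chi_a(\rho)$ such that
$$
\big\|U_af-c_a(\rho)\,\sT_{\Phi_a(\rho)}\sM(d\Phi_a(\rho))\sT_\rho^*f\big\|\leq h^{0.41},
$$
and both terms are concentrated in $B(\Phi_a(\rho),\theta^{-2}\varrho)$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the graph of $\Phi_a$ over $\supp\chi_a$. Integration by parts gives
\begin{equation}\label{OFF}
\langle U_ae_\rho,e_{\rho'}\rangle=O\Big(\big(1+h^{-1/2}\operatorname{dist}((\rho,\rho'),\mathcal G)\big)^{-\infty}\Big).
\end{equation}
The analogous bound holds for the metaplectic operator. This proves the statements about concentration.

After a fixed linear symplectic change of the input variables, $U_a$ has microlocally the kernel $(2\pi h)^{-1/2}e^{i\phi(x,y)/h}b(x,y;h)$. Here $\phi_{xy}\neq0$ and $|b|\leq|\phi_{xy}|^{1/2}\chi_a+O(h)$. Replace $\phi$ by its quadratic Taylor polynomial and $b$ by its leading value at the point corresponding to $\rho$. This gives the metaplectic term. Up to $O(h^\infty)$, both $x$ and $y$ are confined to intervals of length $O(\varrho)$. There the two kernels differ by $O(h^{-3/2}\varrho^3)$, so the Hilbert--Schmidt norm of the difference is $O(h^{-3/2}\varrho^4)=O(h^{0.42})$.
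\end{proof}

\subsection{Spreading in phase space}

The next lemma prevents a state from concentrating on the exceptional sets which appear in Section \ref{PACKET}. The pseudodifferential estimate of an essential norm in its proof is in the spirit of DeWitt--Dolgopyat \cite{DD}.

\begin{lemma}\label{l:spread}
There is $C_*$, independent of $h$, such that for small $h$,
$$
\|\T W_if\|_{L^3}\leq\theta^{1/7}\|\T f\|_{L^3}+C_*\|f\|.
$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the centered Gaussian probability density on $\R^2$ with covariance $hI$. A Gaussian integral gives
$$
(2\pi h)^{-1}|\langle\sM(A)e_0,e_\rho\rangle|=\sqrt2\,\det(1+AA^T)^{1/4}\,(\Gamma*A_*\Gamma)(\rho).
$$
For $A=d\Phi_a$ the prefactor is at most $K\theta^{-1/2}$. The kernel of $\T U_a\T^*$ is $(2\pi h)^{-1}\langle U_ae_\rho,e_{\rho'}\rangle$. Estimate it by Lemma \ref{l:local} when $\rho\in\Omega_a$ and $|\rho'-\Phi_a(\rho)|\leq r$, and by \eqref{OFF} otherwise. By Taylor's formula it is then bounded by
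$$
K\theta^{-1/2}\int\Gamma(\rho'-\Phi_a(y))\chi_a(y)\Gamma(y-\rho)\,dy
$$
plus a kernel whose integrals in either variable are $o(1)$. Consequently
\begin{equation}\label{DOM}
\|\T W_if\|_{L^3}\leq K\theta^{-1/2}\big\|\mathcal B(\Gamma*|\T f|)\big\|_{L^3}+o(1)\|\T f\|_{L^3},
\end{equation}
where
$$
\mathcal BF=\theta^{-1}\,\E\big[(\chi_aF)\circ\Phi_a^{-1}\big].
$$
The operator $\mathcal B$ does not depend on $h$. By \eqref{ONESTEP}, it has norm at most $C$ on every $L^p(\R^2)$.

Let $\mathcal M_a$ be an ordinary pseudodifferential operator of order zero on $\R^2$, compactly supported in the interior of $\Omega_a$, with principal symbol
$$
m_a(\rho,\zeta)=\chi_a(\rho)^{1/2}\,|\zeta|^{1/2}\,|d\Phi_a(\rho)^{-T}\zeta|^{-1/2}.
$$
Then $m_{\bar a}(\Phi_a(\rho),d\Phi_a^{-T}\zeta)\,m_a(\rho,\zeta)=\chi_a(\rho)$. Hence
$$
\mathcal B=\theta^{-1}\,\E\,\mathcal M_{\bar a}^*(\Phi_a)_*\mathcal M_a+\text{compact}.
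$$
The letters $a$ and $\bar a$ have the same law. By Cauchy--Schwarz, the essential norm of $\mathcal B$ on $L^2$ is therefore at most that of $\theta^{-1}\E\mathcal M_a^*\mathcal M_a$, which equals $\sup\theta^{-1}\E m_a^2$. For $A\in SL_2(\R)$, the matrix $A^{-T}$ is conjugate to $A$ by a quarter turn. So this supremum is at most $K\theta\log(1/\theta)$, by \eqref{ONESTEP}.

Let $\mathcal J$ be convolution with a sufficiently narrow mollifier, independent of $h$. Then $\mathcal B(1-\mathcal J)$ has norm at most $K\theta\log(1/\theta)$ on $L^2$ and at most $C$ on $L^\infty$. By interpolation its norm on $L^3$ is at most $K(\theta\log(1/\theta))^{2/3}$. Also, $\mathcal B\mathcal J$ is bounded from $L^2$ to $L^3$. Inserting these bounds in \eqref{DOM} proves the lemma, since $\frac23-\frac12>\frac17$.
\end{proof}

\section{\label{PACKET} Wave packet proof of Theorem \ref{thm3}}

The main estimate is the following, with the notation \eqref{SCALES}.

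\begin{proposition}\label{p:decay}
For small $h$ and every reduced product $W=W_{i_n}\cdots W_{i_1}$ of length $n$,
$$
\|Wf\|\leq h^{1/400}\|f\|+K^n\sigma^{1/6}\|\T f\|_{L^3}.
$$
\end{proposition}

\subsection{Proof of Proposition \ref{p:decay}}

We have $W=L\,\E\,U_w$ with $U_w=U_{a_n}\cdots U_{a_1}$. We estimate $\langle Wf,f'\rangle$ for $\|f'\|=1$.

Tile $\R^2$ by cells $Q$ of width $r$ and height $h^{1/2}$, with centers $\rho_Q$. Put
$$
f_Q=\T^*1_Q\T f,\qquad\|f\|_Q=\|1_Q\T f\|_{L^2}.
$$
Tile $\R^4$ by cubes of side $\delta$. A cube $\square$ is \emph{heavy} for $Q$ if
$$
\PP\big(\rho_Q\in\Omega_w,\ j_w(\rho_Q)\in\square\big)>\delta^{4-\alpha}.
$$
Each $Q$ has at most $\delta^{\alpha-4}$ heavy cubes. If $\rho_Q\in\Omega_w$, we call $Q$ \emph{bad} for $w$ when $j_w(\rho_Q)$ lies in a heavy cube, and \emph{good} otherwise. The cells with $\rho_Q\notin\Omega_w$ contribute $O(h^\infty)\|f\|$ in total, by \eqref{OFF} and iteration of Lemma \ref{l:local}. The radii in this iteration stay below $2L^2r\leq h^{0.48}$ when $\e_0$ is small.

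\subsubsection{The bad cells}

Let $Z_w$ be the union of the bad cells. Fix a horizontal row of cells, and let $X$ be $r$ times the number of bad cells in it. If $X\geq6m\sigma/L$, then by choosing cells one at a time we find at least $(X/2r)^m$ ordered $m$-tuples of bad cells whose centers are $\sigma/L$-separated. By Proposition \ref{p:multi}, a given separated tuple consists of bad cells with probability at most
$$
\delta^{(\alpha-4)m}\delta^{(4-\alpha/2)m}=\delta^{\alpha m/2}.
$$
At most $(15/r)^m$ tuples have their centers in $B_7$. Hence
$$
\E\big[X^m1_{X\geq6m\sigma/L}\big]\leq30^m\delta^{\alpha m/2},
$$
and so $\E X\leq6m\sigma/L+30\delta^{\alpha/2}\leq K\sigma/L$. Summing over the rows gives $\E|Z_w|\leq K\sigma/L$.

Thus $\beta(\rho):=L\,\PP(\rho\in Z_w)$ satisfies $\|\beta\|_{L^1}\leq K\sigma$. By \eqref{SURVIVE}, also $\|\beta\|_{L^\infty}\leq C^n$. Iterating \eqref{TRIV} gives $L\,\E\|U_w^*f'\|^2\leq C_0^n$. By the inequalities of Cauchy--Schwarz and H\"older,
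\begin{equation}\label{BAD}
L\,\E\big|\langle U_w\T^*1_{Z_w}\T f,f'\rangle\big|\leq C_0^{n/2}\Big(\int\beta\,|\T f|^2\Big)^{1/2}\leq K^n\sigma^{1/6}\|\T f\|_{L^3}.
\end{equation}

\subsubsection{Linearization on the good cells}

For $\rho_Q\in\Omega_w$ put
$$
M_{w,Q}=\sT_{\Phi_w(\rho_Q)}\sM(d\Phi_w(\rho_Q))\sT_{\rho_Q}^*.
$$
Replace the factors of $U_w$ one at a time, starting with $U_{a_1}$, using Lemma \ref{l:local}. This gives a number $c$ with $|c|\leq1$ such that
$$
\|U_wf_Q-cM_{w,Q}f_Q\|\leq n2^nh^{0.41}\|f\|_Q\leq h^{1/3}\|f\|_Q.
$$
The error is concentrated in $B(\Phi_w(\rho_Q),2L^2r)$. If two such discs meet, then applying the inverse maps shows that $|\rho_Q-\rho_{Q'}|\leq4L^4r$. For fixed $w$ the discs therefore overlap at most $CL^8h^{-0.01}$ times. So the errors contribute at most $CL^5h^{1/3-0.005}\|f\|\leq h^{1/4}\|f\|$ to $\langle Wf,f'\rangle$.

\subsubsection{Orthogonality on the good cells}

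For $z\in\R^2\setminus0$, let $A_z\in SL_2(\R)$ have first column $z$ and second column orthogonal to $z$. With $z=\partial_x\Phi_w(\rho_Q)$ we have
$$
d\Phi_w(\rho_Q)=A_z\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad1\leq|z|\leq L^2,\quad|t|\leq L^2.
$$
Put $f_0=\sT_{\rho_Q}^*f_Q$ and
$$
\Theta(b,z)=\sup_{|t|\leq L^2}\big|\langle\sT_b\sM(A_z)e^{-ithD_x^2/2}f_0,f'\rangle\big|.
$$
Then $|\langle M_{w,Q}f_Q,f'\rangle|\leq\Theta(j_w(\rho_Q))$.

The function $f_0$ is a superposition of packets $e_{(x,\xi)}$ with $|x|\leq r$ and $|\xi|\leq h^{1/2}$. Schur's test gives
$$
\|hD_x^2f_0\|\leq C\|f\|_Q,\qquad\|h^{-1}x^2f_0\|\leq Ch^{-0.02}\|f\|_Q.
$$
The first bound, the Sobolev inequality in $t$, and \eqref{MOYAL} imply
$$
\int\Theta(b,z)^2\,db\leq ChL^2\|f\|_Q^2.
$$
Translations are generated by linear expressions in $x,hD_x$ divided by $h$, and metaplectic operators by quadratic ones. So on $\frac12\leq|z|\leq2L^2$, the two bounds show that $\Theta$ has local Lipschitz constant at most $L^Ch^{-0.52}\|f\|_Q\leq h^{-1}\|f\|_Q$. Thus $\Theta$ varies by at most $2h\|f\|_Q$ on each cube.

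A cube which is not heavy has probability at most $\delta^{-\alpha}$ times its volume. Therefore
$$
\E\big[1_{Q\text{ good}}\,\Theta(j_w(\rho_Q))^2\big]\leq\delta^{-\alpha}\!\!\int_{|b|\leq8,\ \frac12\leq|z|\leq2L^2}\!\!(\Theta+2h\|f\|_Q)^2\,db\,dz\leq L^Ch^{0.998}\|f\|_Q^2.
$$
There are at most $Ch^{-0.99}$ cells centered in $B_7$, so $\sum_Q\|f\|_Q\leq Ch^{-0.495}\|f\|$ over these cells. It follows that
\begin{equation}\label{GOOD}
L\,\E\sum_{Q\text{ good}}|\langle M_{w,Q}f_Q,f'\rangle|\leq L^Ch^{0.004}\|f\|.
\end{equation}
The exponent $C$ is absolute and $L\leq h^{-2\e_0}$. For small $\e_0$, the estimates \eqref{BAD} and \eqref{GOOD} prove the proposition. \qed

\subsection{Completion of the proof of Theorem \ref{thm3}}

If the theorem fails, then after passing to a subsequence $v$ has a defect measure with $\mu(B_1)>0$. Let $n'=\lceil N\rceil$ and $p=n+n'\leq2N$. Write a reduced product of length $p$ as $WW'$, where $W'$ has length $n'$.

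If $\|f\|=1$, then $\|\T f\|_{L^3}\leq h^{-1/6}$. Lemma \ref{l:spread} and \eqref{TRIV} give
$$
\|W'f\|\leq C_0^{n'},\qquad\|\T W'f\|_{L^3}\leq h^{2/7-1/6}+2C_*C_0^{n'}.
$$
Since $h^{1/400}\leq\sigma^{1/6}$, Proposition \ref{p:decay} yields
$$
\|WW'\|\leq(1+C_*)\big(K\theta^{1/(6m^2)}\big)^N.
$$
Choose $\theta$ so small that $K\theta^{1/(6m^2)}\leq\frac12q^{-2}$. As $h\to0$ we have $N\to\infty$. So for small $h$, every reduced product of length $p$ has norm at most $q^{-2N}\leq q^{-p}$. This contradicts Lemma \ref{l:lower}. \qed

\section{\label{GLANCE} Proof of Theorem \ref{thm2} via glancing reflections}

Suppose that Theorem \ref{thm2} is false. Then there is a sequence of triples $(c_0,c_1,c_2)$ with $\sup|d|\to0$, for each of which \eqref{MAIN} fails. Each triple carries a family $u=u_h$, $h\to0$, such that
$$
\|u\|_{L^2(M)}=1,\qquad\|Pu\|_{L^2(M)}=o(h/\log(1/h)),
$$
and whose Dirichlet or Neumann data tend to $0$ in $L^2(H)$. We show that, for a triple far enough along the sequence, the symmetries from Corollary \ref{c:broken} satisfy the hypothesis of Theorem \ref{thm3} in suitable coordinates.

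This is a statement in classical dynamics. In this section limits are taken along the sequence of triples, and constants depend on $M,\bA,\kappa_0,\ell$.

\subsection{A symmetry close to the identity}

Choose $s_*\in[-\ell,\ell]$ with $d(s_*)\neq0$. Let $\Sigma$ be an embedded piece of $c_1$ of fixed length centered at $s_*$. Let $\mathcal D\subset B^*\Sigma$ be a closed disc of fixed small radius centered at $(s_*,\frac12)$. We regard its points as oriented geodesics crossing $\Sigma$ positively.

Let $R_1,R_2$ be the reflections of such geodesics in $c_1,c_2$, and put $\psi=R_2^{-1}R_1$. This is a symmetry of $v_\Sigma^+$. By interpolation $d\to0$ in $C^\infty$, so $\psi\to\mathrm{id}$ in $C^\infty(\mathcal D)$. The central geodesic is reflected obliquely, and at different points, by the two curves. Hence it is not fixed by $\psi$, and
$$
0<\eta:=\max_{\mathcal D}|\psi-\mathrm{id}|\longrightarrow0.
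$$

Call a quantity \emph{tame} if it is bounded by $\eta^{-o(1)}$, and call a function tame if each of its $C^j$ norms is. The interpolation inequality $\|f\|_{C^j}\leq C_l\|f\|_{C^0}^{1-j/l}\|f\|_{C^l}^{j/l}$, with $l$ arbitrarily large, shows that $(\psi-\mathrm{id})/\eta$ is tame. So there is a disc $\mathcal D'\subset\mathcal D$, of radius $\eta^{o(1)}\to0$, on which $(\psi-\mathrm{id})/\eta$ is within $o(1)$ of a constant unit vector.

After shrinking $\mathcal D'$ by a fixed factor, $\psi$ has a generating function $s\xi'+\eta G(s,\xi')$ with $G$ tame. Replacing $\eta$ by $t\eta$, $0\leq t\leq1$, exhibits $\psi$ on $\mathcal D'$ as the time one map of a Hamiltonian $\eta F_t$. Here $F=F_0$ and $(F_t-F)/\eta$ are tame, and $dF$ is within $o(1)$ of a constant unit covector.

The stable and unstable lines in $B^*\Sigma$ are uniformly transversal on $\mathcal D$. Hence, on $\mathcal D'$,
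\begin{equation}\label{CONE}
|dF(e)|\geq|e|/C
\end{equation}
for all $e$ in a cone of fixed aperture about one of them. We assume that it is the unstable line. In the other case, reverse the direction of time in the next subsection.

\subsection{A bitangent geodesic}

We use the following standard property of the geodesic flow, which is a mixing Anosov flow \cite{KH}.

\begin{lemma}\label{l:connect}
Let $\mathcal C_1,\mathcal C_2\subset SM$ be $C^1$ curves of length at least $\varrho\leq1$, whose tangents make angles bounded below with the weak stable and weak unstable planes. For every $T\geq C\log(2/\varrho)$ there is an orbit segment from $\mathcal C_1$ to $\mathcal C_2$ with length in $[T-1,T+1]$.
\end{lemma}

\begin{proof}
By topological mixing and the local product structure, there is $T_0$ with the following property. The time $T_0$ image of any unit strong unstable segment crosses, transversally and well inside, the surface swept out by any unit strong stable segment in times $|t|\leq\frac12$. By compactness this persists under uniformly small $C^1$ perturbations of the two segments.

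For $t\geq C\log(2/\varrho)$, the time $t$ image of $\mathcal C_1$ has length at least $1$, and its tangents are exponentially close to the strong unstable direction. The analogous statement holds for $\mathcal C_2$ at time $-t$. Take $t=(T-T_0)/2$.
\end{proof}

On a subarc of $c_0$ of fixed length we have $|\kappa|\geq\kappa_0/2$. We use only its middle third. There the lift $s\mapsto c_0'(s)$ satisfies the hypothesis of the lemma. Indeed, its tangent is the flow vector plus $\kappa$ times the vertical vector, and the vertical is uniformly transversal to both weak planes.

Apply the lemma to this lift and to a short vertical segment $s=\mathrm{const}$ through the center of $\mathcal D'$, with $T\to\infty$ and $T=o(\log(1/\eta))$. The flow is tame for such times. So there is an interval $I$ of length $\eta^{o(1)}$ such that every geodesic tangent to $c_0|_I$ crosses the inner half of $\mathcal D'$ after time $T+O(1)$.

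Now apply the lemma with $\mathcal C_1=\mathcal C_2=c_0'(I)$. We obtain a geodesic which crosses $\Sigma$ at time $0$, at a point $\rho_0$ in the inner half of $\mathcal D'$, and which is tangent to $c_0$ at two times $t_1,t_2$ with
\begin{equation}\label{TIMES}
t_1+1\leq t_2\to-\infty,\qquad|t_1|=o(\log(1/\eta)).
\end{equation}
Tangent vectors at $\rho_0$ are identified with normal Jacobi fields $J$ along this geodesic.

\subsection{Reflection near glancing}

Near the tangency at time $t_i$, take Fermi coordinates $(s,y)$ for $c_0$, with $y>0$ on the side towards which $c_0$ bends. Nearby geodesics $\rho$ are graphs $y=Y_\rho(s)$ with $Y_\rho''$ close to $-|\kappa|$. Let $\zeta_i(\rho)=\max Y_\rho$. Then
$$
\zeta_i(\rho_0)=0,\qquad d\zeta_i(\rho_0)J=\pm J(t_i).
$$
If $\zeta_i(\rho)>0$, the geodesic crosses $c_0$ transversally twice. Let $\beta_i(\rho)$ be its reflection at the second crossing. By Corollary \ref{c:broken}, the germs of $\beta_i$ are symmetries of $v_\Sigma^+$.

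The Morse lemma with parameters gives a coordinate $\omega$ along the geodesic in which $Y_\rho=\zeta_i(\rho)-\omega^2$. Reflect the geodesic, at the point with coordinate $\omega$, in the curve $y=\mathrm{const}$ through that point. The result depends smoothly on $(\rho,\omega)$. It equals $\rho$ for $\omega=0$, and $\beta_i(\rho)$ for $\omega=\sqrt{\zeta_i}$. At $\rho_0$ it turns the geodesic through the angle $2\sqrt{2|\kappa|}\,\omega+O(\omega^2)$. Hence
\begin{equation}\label{BETA}
\beta_i(\rho)=\rho+\sqrt{\zeta_i(\rho)}\,Z_i\big(\rho,\sqrt{\zeta_i(\rho)}\big),
\end{equation}
where $Z_i(\rho_0,0)$ is a Jacobi field with $J(t_i)=0$ and $|J'(t_i)|=2\sqrt{2|\kappa|}$.

These functions are uniformly smooth in a chart at time $t_i$. By \eqref{TIMES}, in the chart $B^*\Sigma$ they are tame for $|\rho-\rho_0|,|\omega|\leq\eta^{o(1)}$. At time $0$, the field $Z_i(\rho_0,0)$ has length bounded below, and its direction tends to the unstable one. By \eqref{CONE},
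$$
b_i:=dF(\rho_0)Z_i(\rho_0,0)\qquad\text{satisfies}\qquad1/C\leq|b_i|\leq\eta^{-o(1)}.
$$
Moreover $|\{\zeta_1,\zeta_2\}(\rho_0)|=|J(t_2)|$, where $J(t_1)=0$ and $J'(t_1)=1$. This number is tame, and it is at least $1$ because the curvature is negative.

Introduce the affine coordinates
$$
x_i=\eta^{-1/2}\,d\zeta_i(\rho_0)(\rho-\rho_0),\qquad i=1,2.
$$
Their Poisson bracket is a constant $\varpi$ with $\eta^{-1}\leq|\varpi|\leq\eta^{-1-o(1)}$. Let $\mathcal Q=\{x_1>0,\ x_2>0\}$. On compact subsets of $\mathcal Q$, and with all derivatives in $x$, we have $\rho-\rho_0=O(\eta^{1/2-o(1)})$ and $\zeta_i=\eta^{1/2}x_i+O(\eta^{1-o(1)})$. Taylor's formula and \eqref{BETA} give, in the same sense,
$$
F_t\circ\beta_i=F(\rho_0)+b_i\,\eta^{1/4}\sqrt{x_i}+O(\eta^{1/2-o(1)}).
$$
The time one map $\psi_i$ of the Hamiltonian $\eta F_t\circ\beta_i$ is locally $\beta_i^{-1}\psi\beta_i$, so it is a symmetry. With respect to the standard area form in $(x_1,x_2)$, and up to an additive constant, its Hamiltonian is
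\begin{equation}\label{SQRT}
\tau_i\big(\sqrt{x_i}+o(1)\big)\ \text{ in }C^\infty(\mathcal Q),\qquad0<|\tau_i|=\eta^{5/4}|\varpi b_i|\leq\eta^{1/4-o(1)}.
\end{equation}

After possibly exchanging $x_1$ and $x_2$, the change of coordinates is an affine symplectic map followed by a dilation. It is quantized by a unitary operator if we replace $h$ by $|\varpi|h$. For each triple, $\varpi$ is fixed while $h\to0$. Let $v$ denote $v_\Sigma^+$ in the new coordinates.

\subsection{Generating all Hamiltonian flows}

Let $\mathfrak L$ be the set of $f\in C^\infty(\mathcal Q)$ with the following property: for every $t$, on every compact subset of its domain, $\exp(tH_f)$ is a $C^\infty$ limit, along the sequence of triples, of symmetries of the corresponding families $v$.

\begin{lemma}\label{l:lie}
$\mathfrak L=C^\infty(\mathcal Q)$.
\end{lemma}

\begin{proof}
By a diagonal argument, $\mathfrak L$ is closed. The flows of $f_1+f_2$ and $\{f_1,f_2\}$ are limits of compositions of the flows of $f_1$ and $f_2$, by the Lie product and commutator formulas. The convergence is locally $C^\infty$, as one sees by applying the formulas to the induced flows on jets. So $\mathfrak L$ is a Lie algebra; compare \cite{Gl}.

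By \eqref{SQRT}, $\psi_i^{\lfloor t/\tau_i\rfloor}$ is the time $t+o(1)$ map of a time dependent Hamiltonian $\sqrt{x_i}+o(1)$. Therefore $\sqrt{x_1},\sqrt{x_2}\in\mathfrak L$. Put
$$
f_{jl}=x_1x_2X_1^jX_2^l,\qquad X_1=x_1^{-1/2}x_2^{-1},\qquad X_2=x_1^{-1}x_2^{-1/2}.
$$
Then $f_{10}=\sqrt{x_1}$ and $f_{01}=\sqrt{x_2}$, and
$$
\{f_{10},f_{jl}\}=\pm\tfrac12\big(1-j-\tfrac l2\big)f_{j+1,l},\qquad\{f_{01},f_{jl}\}=\pm\tfrac12\big(1-\tfrac j2-l\big)f_{j,l+1}.
$$
The first formula with $(j,l)=(0,1)$ gives $f_{11}\in\mathfrak L$. Both coefficients are nonzero for $j,l\geq1$, so all these $f_{jl}$ lie in $\mathfrak L$. Thus $\mathfrak L$ contains $f_{11}$ times every polynomial in $X_1,X_2$. Now $f_{11}>0$, and $(X_1,X_2)$ is a global coordinate system on $\mathcal Q$. By the Weierstrass theorem these functions are dense in $C^\infty(\mathcal Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
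Each element of $\mathcal F$ is a composition of shears, and each shear is the time one map of a complete Hamiltonian flow on $\R^2$. The resulting broken trajectories from $\overline{B_{20}}$ stay in a compact set. Move the origin of the coordinates $x$ to a fixed point so far inside $\mathcal Q$ that this set is contained in $\mathcal Q$.

By Lemma \ref{l:lie}, for a triple far enough along the sequence, each element of $\mathcal F$ is within $\e$ in $C^k(B_{20})$ of a symmetry of $v$. Fix such a triple. Theorem \ref{thm3} shows that $v_\Sigma^+\equiv0$ on a nonempty open subset of $B^*\Sigma$. By Lemma \ref{l:trace}(i), $\|Op_h(a)u\|\to0$ as $h\to0$, for some $a$ with $a|_{S^*M}\not\equiv0$. This contradicts \eqref{DJN}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm1}}

Choose $\ell$ so small that $\bA$-bounded arcs $[-3\ell,3\ell]\to M$ are embedded, with tubular neighborhoods of uniform size. These arcs form a compact set in $C^\infty$.

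If two of them are sufficiently $C^1$ close, then the second contains the normal graph of a small function $d$ over the part $[-2\ell,2\ell]$ of the first, and its midpoint lies over $[-\ell,\ell]$. The derivatives of $d$ are bounded by constants $A_j'\geq A_j$ depending only on $M$ and $\bA$. Let $\eta_0$ be given by Theorem \ref{thm2} for $\bA',\kappa_0,\ell$. Partition the compact set of arcs into finitely many classes, say $N_0$, so that any two arcs in one class are related in this way with $|d|\leq\eta_0$. Take $L_0>2\ell N_0+6\ell$.

Let $H$ be as in the theorem. From each class which contains a subarc of $H$, choose one such subarc as a representative. Suppose that for every subarc of length $6\ell$, the function $d$ relating it to its representative vanishes on $[-\ell,\ell]$. Then $H$ is covered by the middle thirds of the representatives and two end pieces of length $3\ell$. This gives $|H|\leq2\ell N_0+6\ell$, which is false.

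So $H$ contains a pair $c_1,c_2$ as in Theorem \ref{thm2}. It also contains an arc $c_0$ of length $4\ell$ on which $\max|\kappa|\geq\kappa_0$. Hence \eqref{MAIN} holds for a subset of $H$, and therefore for $H$. \qed

\begin{rem}
The pair $c_1,c_2$ was used only to produce $\psi$. The same proof gives \eqref{MAIN} for a non-geodesic curve of any length whose broken Poincar\'e maps are not discrete, in the sense that nontrivial ones converge to the identity in $C^\infty$ on some disc. The method gives no information in the discrete case.
\end{rem}

\end{document}
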